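\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\makeatletter
\renewcommand{\paragraph}{\@startsection{paragraph}{4}{\z@}{1ex}{-\fontdimen2\font}{\bfseries}}
\makeatother

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\hH}{\widehat{\mathcal H}}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
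\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Symp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\area}{area}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Classifying Orbits of Square-Tiled Surfaces]{Classifying Orbits of Square-Tiled Surfaces in All Strata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the $\SL_2\bZ$-orbits of primitive square-tiled surfaces in every component of every stratum of genus at least three, outside one proper algebraic subvariety.
An orbit is determined by the number of squares and the periods modulo $2$.
In particular, a non-hyperelliptic component has exactly two such orbits for each large number of squares.
The main step is a quantitative density theorem for closed orbits, proved using entropy.
\end{abstract}

\maketitle

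\section{Introduction}

Let $\cH$ be a connected component of a stratum of holomorphic $1$-forms $(X,\omega)$ of genus $g\geq 3$.
By work of Eskin, Mirzakhani and Mohammadi \cite{EM,EMM}, the closures of $\GL_2^+\bR$-orbits in $\cH$ are affine invariant manifolds.
Filip \cite{Filip} proved that these are algebraic varieties over $\overline\bQ$.
Each one is an irreducible component of a locus cut out by an endomorphism condition on the Jacobian and a torsion condition on the zeros.
To pass from these equations to a classification, one has to know how many components they define.

Eskin, Filip and Wright \cite{EFW} showed that the proper affine invariant manifolds which do not consist of torus covers all lie in one proper subvariety.
Torus covers, in contrast, are dense in $\cH$.
The basic ones are the \emph{square-tiled surfaces}, i.e.\ the covers $X\to\bR^2/\bZ^2$ branched only over the origin.
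Such a cover of degree $n$ is given by a horizontal and a vertical permutation of its $n$ squares.
We call it \emph{primitive} if its absolute periods generate $\bZ^2$.
Primitive covers of degree $n$ sweep out a finite union of Teichm\"uller curves, and these curves correspond to the $\SL_2\bZ$-orbits of covers.

In this paper we determine the orbits.
The only invariant needed besides $n$ is the \emph{type}, defined as follows.
\begin{itemize}
\item If $\cH$ is not hyperelliptic, there are two types. The type records whether or not the horizontal and vertical permutations are both even.
\item If $\cH$ is hyperelliptic, the type is $(l_0;\{l_1,l_2,l_3\})$. These numbers count the Weierstrass points which are not zeros of $\omega$ and lie above the origin, respectively above the three points of order two. Their sum is $2g+1$ in $\cH(2g-2)$ and $2g+2$ in $\cH(g-1,g-1)$. At least three of them are nonzero, and $l_1\equiv l_2\equiv l_3\equiv n \bmod 2$.
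\end{itemize}

\begin{theorem}
\label{thm:main}
There are an integer $n_0$ and a finite union $\cZ\subsetneq\cH$ of affine invariant manifolds with the following property.
For $n\geq n_0$, two primitive surfaces with $n$ squares in $\cH\setminus\cZ$ lie in the same $\SL_2\bZ$-orbit if and only if they have the same type.
Every type listed above occurs.
\end{theorem}

The set $\cZ$ cannot be omitted, since it must contain loci of covers of higher genus surfaces, Prym loci, and so on.
It does not depend on $n$.
The next two consequences are proved in \S\ref{subsec:end}.

\begin{corollary}
\label{cor:minimal}
Let $\cH$ be a component of $\cH(2g-2)$.
After enlarging $\cZ$, every orbit closure in $\cH$ is either $\cH$ itself, or contained in $\cZ$, or one of the Teichm\"uller curves listed by Theorem~\ref{thm:main}.
\end{corollary}

\begin{corollary}
\label{cor:galois}
After enlarging $\cZ$ and $n_0$, the Teichm\"uller curves listed by Theorem~\ref{thm:main} are defined over $\bQ$.
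If $\cH$ is not hyperelliptic, the two curves of degree $n$ parametrize covers with monodromy group $A_n$ and $S_n$ respectively.
\end{corollary}

The orbits in $\cH(2)$ were classified by Hubert and Leli\`evre \cite{HL} for $n$ prime, and by McMullen \cite{McM} in general.
Lanneau and Nguyen treated the Prym loci in $\cH(4)$ and $\cH(6)$ \cite{LN1,LN2}.
Jeffreys and Matheus \cite{JM} list these as the known cases.
For partial results in $\cH(1,1)$ see Duryev \cite{Duryev}.
The hyperelliptic invariant goes back to Kani and to \cite{HL}, and the permutation group was studied by Zmiaikou \cite{Zm}.
Delecroix and Leli\`evre conjectured that these invariants classify the orbits in $\cH(4)$ outside the Prym locus (see \cite{MMY}).
Theorem~\ref{thm:main} is the statement of that conjecture for large $n$, extended to all strata of genus at least three.
The analogous problem for covers with group $\SL_2\bF_p$ is studied by Bourgain, Gamburd and Sarnak \cite{BGS} and by Chen \cite{Chen}.

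In genus two, one can follow all the cylinders in a given direction by explicit formulas.
In higher genus there are no such formulas, and the main difficulty is to exclude small orbits on which arithmetic coincidences always occur.
We do this by showing that the orbits in question are $n^{-\delta}$-dense (see Theorem~\ref{thm:dense}).
An orbit which passes that close to a fixed Teichm\"uller curve contains a large polynomial family of surfaces, and this family can be sieved.

\begin{remark}
\leavevmode
\begin{itemize}
\item[(i)] Neither $\cZ$ nor $n_0$ is effective, because the proof uses \cite{EMM}.
We do not treat non-primitive surfaces.
In $\cH(2g-2)$ this is no restriction, since a linear change of coordinates makes any square-tiled surface there primitive.
\item[(ii)] Several ingredients adapt known ideas.
Twisting cylinders of coprime widths independently comes from \cite{HL}, and our re-cuttings extend the butterfly moves of \cite{McM}.
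The sieve is a form of Ekedahl's \cite{Ekedahl}.
Step~1 in the proof of Theorem~\ref{thm:dense} is in the spirit of the asymptotic product structure of Barreira, Pesin and Schmeling \cite{BPS}.
Passing from large dimension to density by a spectral gap is a standard device, used in strata by Sanchez \cite{Sanchez}.
The homogeneous analogue of Theorem~\ref{thm:dense} is due to Einsiedler, Margulis and Venkatesh \cite{EMV}.
\end{itemize}
\end{remark}

\paragraph{Outline of the paper.}
Section~\ref{sec:background} identifies the type with a congruence invariant of the periods.
It also states the results we use and proves the sieve lemma.

Section~\ref{sec:special} treats a special class of surfaces, namely those which contain a large torus and satisfy some coprimality conditions.
It shows that they lie in a single orbit.

Section~\ref{sec:dense} proves the density theorem.
Section~\ref{sec:final} uses it to find a surface of the special class in each orbit, and deduces the classification.

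\paragraph{Conventions.}
We replace $\cH$ by a component of the finite cover on which the zeros are labeled.
Charts are taken away from surfaces with translation automorphisms.
We write $A\ll B$ for $A=O(B)$, and $\det(u,w)$ for the determinant of two vectors in $\bR^2$.

\section{Periods and congruences}
\label{sec:background}

\subsection{Monodromy}

\paragraph{Setup.}
Let $\Sigma$ be the set of zeros and let $V=H^1(X,\Sigma;\bZ)\cong H_1(X\setminus\Sigma;\bZ)$, of rank $d$.
It carries the intersection form $\langle\,,\rangle$, whose radical is the kernel of the map to $\overline V=H^1(X;\bZ)$.
The periods of a surface form a class $x=(\Re x,\Im x)\in V\otimes\bR^2$, with $\area(x)=\langle\Re x,\Im x\rangle$.
A class with coefficients in a ring $R$ is \emph{primitive} if it maps $H_1(X;R)$ onto $R^2$.

A \emph{chart} $U$ is a small relatively compact open set of marked surfaces of area one, identified with a set of period classes.
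The integral classes in $\GL_2^+\bR\cdot U$ are square-tiled surfaces.
Two primitive ones which lie in one $\GL_2^+\bR$-orbit in $\cH$ lie in one $\SL_2\bZ$-orbit.

Let $\phi:V\to\bF_2$ be the quadratic form whose value on a simple closed curve is its winding number plus one \cite{Johnson,KZ}.
On a square-tiled surface, $\Im x$ is dual to the union of the core curves of the rows.
So the horizontal permutation has sign
\begin{equation}
\label{eqn:sign}
(-1)^{\area(x)+\phi(\Im x)}
\end{equation}
and the same formula with $\Re x$ gives the sign of the vertical one.

In a hyperelliptic component there are $d+1$ Weierstrass points $w$ outside $\Sigma$.
Through each passes an arc $e_w$ with ends in $\Sigma$ which is symmetric under the involution.
The classes $e_w$ generate $H_1(X,\Sigma;\bF_2)$, with the single relation $\sum e_w=0$, and $w$ lies above the point $x(e_w)/2$.
A class modulo $2$ is primitive exactly when the function $w\mapsto x(e_w)$ takes at least three values.

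In both cases, therefore, the type is defined for any primitive class modulo $2$.

Let $\Symp^\#V$ be the group of isometries of $V$ which fix the radical pointwise.
It contains the monodromy group $\Gamma$ of $\cH$.

\begin{proposition}
\label{prop:monodromy}
Let $N$ be even.
The group $\Gamma\times\SL_2\bZ$ is transitive on the primitive classes modulo $N$ of given area and type.
\end{proposition}

This is essentially known (compare \cite{AMY,GR,CS}).
We deduce it from two theorems of Janssen \cite[Thms.~2.5 and 3.8]{Janssen}.
Suppose a group is generated by transvections along vectors which span $V$, and that the graph joining two vectors of product $\pm1$ is connected.
Then the group contains the level two subgroup of $\Symp^\#V$.
If the same hypotheses hold modulo $2$, if $\phi=1$ on the vectors, and if six of them intersect according to the diagram $E_6$, then the group modulo $2$ is the full stabilizer of $\phi$ in $\Symp^\#(V/2V)$.

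\begin{proof}
The transvection along any cylinder belongs to $\Gamma$.
Each component contains a surface with a single horizontal cylinder \cite{KZ}.
Let $c$ be its core.
For each horizontal saddle connection there is a cylinder which joins its two copies and crosses $c$ once.
Their cores $c_i$ together with $c$ form a basis of $V$.
So $\Gamma$ contains the level two subgroup.

By Witt's theorem, $\Symp^\#V$ is transitive on primitive classes of given area modulo $N$.
The stabilizers are smooth, so by Hensel's lemma the level two subgroup is transitive on those with a given reduction modulo $2$.
It remains to treat $N=2$.

In the hyperelliptic case, $\Gamma$ acts on the $e_w$ as the full symmetric group (see \cite{AMY}), and the claim follows.

For the other components, consider the cylinder with bottom $(0,1,2,3,4)$ and top $(0,2,1,4,3)$, which lies in $\cH^{odd}(4)$.
Here the classes $c,c_0,c_1,c_1+c_2,c_3,c_3+c_4$ form an $E_6$ modulo $2$.
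Every non-hyperelliptic component is reached from $\cH^{odd}(4)$ by bubbling small handles and breaking up the zero \cite{KZ}, and cylinders persist under these operations.
So $\Gamma$ modulo $2$ is the stabilizer of $\phi$.

Now take $x,x'$ of the same area and type.
After applying $\SL_2\bZ$, their components have the same values of $\phi$.
Choose $M\in\Symp^\#V$ with $Mx=x'$.
Then $\phi\circ M^{-1}=\phi+\langle u,\cdot\rangle$ for some $u$ orthogonal to $x'$.
We may assume $\phi(u)=0$: if $\phi$ is nonzero on the radical we adjust $u$, and otherwise this follows from the equality of the Arf invariants.
Composing $M$ with the transvection along $u$ gives an element which preserves $\phi$ and takes $x$ to $x'$.
\end{proof}

\begin{lemma}
\label{lem:exist}
Let $U$ be a chart and $\xi$ a primitive class modulo $2$.
For all large $n\equiv\area(\xi)$, the set $\GL_2^+\bR\cdot U$ contains a primitive integral class of area $n$ which reduces to $\xi$.
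\end{lemma}

\begin{proof}
Fix $u\equiv\Re\xi$, with primitive image in $\overline V$, which is a positive multiple of the real part of a point of $U$.
The solutions $u'\equiv\Im\xi$ of $\langle u,u'\rangle=n$ form a coset of $2u^\perp$.
Those in a ball of radius $\gg n$ satisfy $(u,u')\in\GL_2^+\bR\cdot U$.
The pair is primitive if the image of $u'$ in $\overline V/\bZ u$ is a primitive vector.
This image is nonzero modulo $2$.
In suitable coordinates, two of its entries vary independently in long progressions of difference $2$, and we choose them without a common odd factor.
\end{proof}

\subsection{Dynamics}
\label{subsec:dynamics}

A \emph{congruence cover} $\hH$ is a component of the space of surfaces of area one equipped with a class in $V\otimes(\bZ/N)^2$.
Its Masur--Veech probability measure $\mu$ is ergodic.
The closed orbit of a square-tiled surface lifts to a congruence cover, by means of its periods modulo $N$.
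We use the following facts.

\paragraph{(D1) Equidistribution.}
There are countably many affine invariant manifolds.
Call a sequence of closed orbits \emph{generic} if each proper affine invariant manifold contains only finitely many of its terms.
The invariant probability measures on a generic sequence converge to the Masur--Veech measure \cite[Thm.~2.3, Cor.~2.5]{EMM}.
By ergodicity, the same holds for their lifts to $\hH$.
Their Siegel--Veech constants for saddle connections are bounded \cite{Dozier}.

\paragraph{(D2) Hyperbolicity.}
We use the metric of \cite{AGY}, in which $h\in\SL_2\bR$ is $\|h\|^2$-Lipschitz.
The unstable space of the geodesic flow $g_t$ at $x$ consists of the real classes orthogonal to $\Im x$.
For each compact set $K$ there is a $T$ such that any orbit segment which begins and ends in $K$, and spends time $T$ in $K$, expands the unstable space by a factor of at least $2$.
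The symmetric statement holds for the stable space \cite[Prop.~4.3]{AG}.

\paragraph{(D3) Spectral gap.}
The representation of $\SL_2\bR$ on $L^2_0(\hH)$ has no almost invariant vectors.
For the stratum this is proved in \cite{AGY}, and it passes to finite covers as follows.
If it failed on the cover, there would be an orthonormal sequence of almost invariant functions.
The fiberwise norm of a linear combination of late terms is almost invariant on the base, so it is almost constant.
Any fixed number of late terms would then be almost orthonormal on some fiber, which is absurd.

\paragraph{(D4) The algebraic hull.}
Let $\tau$ be the plane spanned by $\Re x$ and $\Im x$, and write $\overline V_\bR=\tau\oplus\tau^\perp$.
The algebraic hull of the cocycle $V_\bR$ over the $\SL_2\bR$-action on $(\hH,\mu)$ is the stabilizer of $\tau$ in $\Symp^\#V_\bR$.
For all but finitely many terms of a generic sequence, the affine group of the surface has Zariski dense image in $\SL(\tau)\times\Symp(\tau^\perp)$.
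These are \cite[Thms.~1.2 and 1.3]{EFW}.

\begin{corollary}
\label{cor:nomeasure}
Consider the bundle over $\hH$ of nonzero proper subspaces of $\tau^\perp$, and the bundle of lines in $\ker x\subset H_1(X,\Sigma;\bR)$.
Neither carries an $\SL_2\bR$-invariant measure which projects to $\mu$.
\end{corollary}

\begin{proof}
By cocycle reduction \cite[3.2.4, 3.2.6, 5.2.11]{Zimmer}, the hull would preserve a probability measure on the fiber.
The hull is generated by unipotent elements, so by Poincar\'e recurrence it would fix each point of the support.
But it has no fixed point on either fiber.
\end{proof}

\subsection{A sieve}

\begin{lemma}
\label{lem:sieve}
Fix $D,C,\delta>0$ and an integer $Q$ divisible by all primes up to $D^2$, and let $n$ be large.
Consider at most $D$ families, each of at most $D$ polynomials in $\bZ[t_1,\dots,t_m]$ with $m\leq C$, of degree at most $D$ and with coefficients bounded by $n^C$.
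Suppose that in each family the polynomials have no common nonconstant factor, and no prime $p\nmid Q$ divides all their coefficients.

Then there is an integer point $t\in[0,n^\delta]^m$ at which no prime $p\nmid Q$ divides all the values of any one family.
\end{lemma}

\begin{proof}
Put $P=\frac\delta4\log n$.
For each $p\nmid Q$ there is a residue of $t$ modulo $p$ at which no family vanishes, because $p>D^2$.
Impose these residues for all such $p\leq P$.
The product of these primes is at most $n^{\delta/2}$.
After an affine substitution, $t$ ranges over a cube of side $L\gg n^{\delta/2}$.

We claim that for each family, the proportion of $t$ at which the values have a common prime factor $p>P$ is $O(1/\log\log n)$.
The proof is by induction on $m$, the case $m=0$ being the hypothesis.
Write $t=(t',t_m)$.
The ideal of the family contains a nonzero $R\in\bZ[t']$ of bounded degree, with coefficients $n^{O(1)}$.
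Discard the $t'$ with $R(t')=0$, a proportion $O(1/L)$.
The coefficients of the powers of $t_m$ form a family in $\bZ[t']$ with the same properties.
By induction, we can discard the $t'$ at which they have a common prime factor $p>P$.

For each remaining $t'$, only primes dividing $R(t')$ matter.
There are $O(\log n/\log P)$ of them above $P$, and each excludes a proportion $O(1/P)$ of the values of $t_m$.
\end{proof}

\section{Surfaces with a large torus}
\label{sec:special}

In this section we connect to each other all the surfaces which contain a large torus and satisfy certain coprimality conditions.

\subsection{Models}

\paragraph{Setup.}
Let $Y$ be a translation surface of genus $g-1$ with marked set $\Sigma$ and a saddle connection $v$.
We use the same letter for a cycle and for its holonomy.
Let $T=\bR^2/\Lambda$ be a torus in which the segment $v$ embeds.
Slit both surfaces along $v$ and glue them crosswise to obtain $X=Y\#T$.
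Then $H_1(X,\Sigma)=H_1(Y,\Sigma)\oplus H_1(T)$, and we write the periods as $x=(y,x_T)$.

A \emph{band} in $Y$ is an annulus made of parallelograms bounded by saddle connections.
They are stacked along sides of holonomy $v$, one of which is $v$ itself.
The other sides $\eta_i$ are oriented so that $\det(v,\eta_i)>0$.
We denote a band by its core $\gamma=\sum\eta_i$.
The dual class $\gamma^*\in H^1(Y,\Sigma;\bZ)$ is normalized by $\gamma^*(v)=1$.
Replacing $v$ by $v+w$ in all the parallelograms changes $y$ to $y+\gamma^*\otimes w$.

We use two kinds of model.
\begin{itemize}
\item[(I)] The surface $Y$ has a band consisting of a single parallelogram. Only such bands are considered.
\item[(II)] The surface $Y$ is a cyclic stack of layers, each a cylinder of circumference $v$ or a torus slit along $v$, and $v$ is one of the interfaces.
We consider only bands which have one parallelogram in each layer, and for which some vector $a$ satisfies
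\begin{equation}
\label{eqn:admissible}
\begin{gathered}
0<\det(v,a)<1-\area(Y),\\
\det(v+\gamma+a,a)>0,\qquad \det(v+\gamma+a,\eta_i)>0\ \text{ for all } i.
\end{gathered}
\end{equation}
\end{itemize}
Both structures persist under small deformations of $y$ and under $\SL_2\bR$.

\begin{lemma}
\label{lem:models}
There is a model $Y$, carrying a band, such that $Y\#T\in\cH$.
\end{lemma}

\begin{proof}
We follow the classification of components in \cite{KZ}.

\emph{The odd component of $\cH(2k_1,\dots,2k_m)$.}
Stack a cylinder, $k_1$ slit tori, a cylinder, $k_2$ slit tori, and so on.
Each torus contributes $1$ to the Arf invariant.
The remaining handle is spanned by the core of a cylinder, where $\phi=1$, and by a transverse curve corrected by one curve in each torus, where $\phi=g$.
So the parity is odd.
There are at least three homologous saddle connections, so the component is not hyperelliptic.
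Omitting one torus gives a model of kind (II).
If the $\eta_i$ are parallel and $Y$ is small, a short vector $a$ parallel to them satisfies \eqref{eqn:admissible}.

All other components have a model of kind (I).
Note that if $Y$ has a single horizontal cylinder, each horizontal saddle connection is the base of such a band.

\emph{Hyperelliptic components.}
Let $Y$ be a single cylinder whose top intervals are the bottom ones in reverse order, and let $v$ be one of them.

\emph{Other components with at least two zeros.}
Let $m_1,m_2$ be the orders of two zeros.
Take a one-cylinder surface $Y_0$ of genus $g-1$ on which these are replaced by a single point of order $m_1+m_2-2$.
Break this point into points of orders $m_1-1$ and $m_2-1$ joined by a short horizontal $v$.
If the stratum is disconnected, then $g\geq4$ and we take $Y_0$ in the odd component.
Then $X$ is not in a hyperelliptic component, since it degenerates to $Y_0\cup T$.
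Its parity, when defined, is that of $Y_0$ plus one, and so it is even.

\emph{The even component of $\cH(2g-2)$, where $g\geq4$.}
Take $Y_0\in\cH(2g-6)$ of odd parity.
Cut a short slit from the zero to a regular point and glue in a cylinder.
This cylinder is the band, and $v$ is a cross curve of it.
The parities of $X$ and $Y_0$ differ by a local contribution which does not depend on $Y_0$.
It equals $1$, since a torus $Y_0$ gives $X\in\cH^{hyp}(4)$.
For generic periods, a hyperelliptic involution of $X$ would induce an involution of $Y_0$ exchanging the ends of the slit, which is impossible.
\end{proof}

Let $s$ be the rank of $H^1(Y,\Sigma;\bZ)$ and put $Q_1=(s+2)!$.
Let $\gamma$ be the band given by Lemma~\ref{lem:models}.
The next proof uses horocycles in twist tori, as in \cite{Wright}.

\begin{lemma}
\label{lem:span}
There is a ball $\cB$ of models of area less than $1/3$, on which there are bands $\gamma_1,\dots,\gamma_s$ such that the $\gamma_k^*$ form a basis of $H^1(Y,\Sigma;\bQ)$ and $\gamma_k^*\equiv\gamma^*\bmod Q_1$.
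\end{lemma}

\begin{proof}
Start with a ball of small models on which $\gamma$ persists.
Let $S(Y)$ be the real span of the duals of those bands on $Y$ which are congruent to $\gamma$.
Bands persist, so we may shrink the ball to one on which $S(Y)=S$ is constant.

We may also assume that every closed leaf parallel to $v$ crosses the band $\gamma$.
In case (II) this is automatic.
In case (I), no other saddle connection is homologous to $v$, since it would cross the parallelogram and so be longer than $v$.
For generic $Y$, then, $v$ is the only saddle connection in its direction, and all infinite leaves in that direction are dense.
The assertion holds near such a $Y$ by compactness.

Rotate so that $v$ is horizontal, and take $Y$ with $\Im y$ rational.
It is a union of horizontal cylinders with cores $c_i$ and heights $h_i$.
Perturb the heights so that the moduli are rationally independent.
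By Kronecker's theorem, the horocycle through the perturbed surface returns arbitrarily close to it, with the marking changed by twists of orders $k_i\in Q_1\bZ$.
The vectors $(k_i)$ which occur have full span.
Pulling back $\gamma$ gives bands with duals $\gamma^*\pm\sum k_i\langle\gamma,c_i\rangle c_i^*$, and all $\langle\gamma,c_i\rangle$ are nonzero.

Therefore $S$ contains each $c_i^*$, and hence $\Im y=\sum h_ic_i^*$.
These classes are dense in an open subset of the annihilator of $v$.
Since $\gamma^*\in S$ and $\gamma^*(v)=1$, the space $S$ is everything.
\end{proof}

\begin{lemma}
\label{lem:class}
Let $\hat n\in\widehat\bZ$, and fix a type compatible with the parity of $\hat n$.
There is a class $\xi=(y_0,\xi_T)\in V\otimes\widehat\bZ^2$ of area $\hat n$ and of this type, such that $\det\xi_T$ is a unit and each $y_0(\gamma_k)$ is nonzero modulo every prime.
\end{lemma}

\begin{proof}
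It suffices to find $y_0$ modulo each prime $p$, with $\area(y_0)\neq\hat n$ and all $y_0(\gamma_k)\neq0$, and with the right type when $p=2$.
For $p>s+2$, this asks that a nonzero polynomial of degree $s+2$ not vanish.

For smaller $p$ all $\gamma_k$ are congruent to $\gamma$.
Choose $u$ with $\langle u,\gamma^*\rangle=1$ and take $y_0=(u,(\hat n-1)\gamma^*)$.
Suppose $p=2$ and $\cH$ is not hyperelliptic.
Since $Y$ has genus at least two, there is a class orthogonal to $u$ and $\gamma^*$ on which $\phi=1$.
Adding it to the components of $y_0$ produces both types.

Suppose $p=2$ and $\cH$ is hyperelliptic.
Let $a,b$ be a basis of $H_1(T)$.
The three Weierstrass points in $T$ have $e_w=v+a,\ v+b,\ v+a+b$, and the center of the band has $e_w=v+\gamma$.
So we need $\xi$ to take distinct values on the first three classes, and one of these values again on the fourth.
A primitive class takes at least three values and repeats one of them, so this can be arranged by permuting the Weierstrass points.
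\end{proof}

\subsection{The statement}

Fix $\xi$ as in Lemma~\ref{lem:class}, and a ball $\cB_0$ with closure in $\cB$.
Fix an integer $Q$ divisible by $Q_1$ and by the index of $\sum\bZ\gamma_k^*$ in $H^1(Y,\Sigma;\bZ)$.
We also take $Q$ divisible by all primes up to a bound depending only on $\cH$, so that Lemma~\ref{lem:sieve} applies below.

Let $0<\delta<1/2$, and let $n\equiv\hat n\bmod Q^2$ be large.
A \emph{frame} is an element $h\in\SL_2\bR$ with $\|h\|\leq n^{1/2-\delta}$.
For an integral class $y$ put
\[
B=B(y)=n-\area(y).
\]
In case (II), let $P=P(y)$ be the product of the areas $A_i$ of the torus layers of $Y$.
Write $\gcd(v)$ for the greatest common divisor of the coordinates $v_1,v_2$ of $v$.

\begin{definition}
\label{def:good}
An integral class $y\equiv y_0\bmod Q$, with $hy/\sqrt n\in\cB$ for some frame $h$, is \emph{good} if
\begin{itemize}
\item[(I)] each vector $y(\gamma_k)$ is primitive, respectively
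\item[(II)] $\gcd(B,v_1P,v_2P)=1$.
\end{itemize}
A \emph{good surface over $y$} is a surface $Y\#T$ where $\Lambda\subset\bZ^2$ has index $B$, and where $\Lambda+\bZ\gamma_1=\bZ^2$ in case (I), respectively $\Lambda+\bZ v=\bZ^2$ in case (II).
\end{definition}

Note that $B$ is prime to $Q$, that $B>2n/3$, and that $\gcd(v)\ll n^{1-\delta}$.

\begin{theorem}
\label{thm:special}
For $n$ large, the good surfaces with $y\equiv y_0\bmod Q^2$ and $hy/\sqrt n\in\cB_0$ for some frame $h$ all lie in one $\SL_2\bZ$-orbit.
\end{theorem}

All our moves come from the following observation.

\begin{lemma}
\label{lem:twist}
Let $Y$ have integral periods, and let $e$ be the primitive vector in the direction of $v$.
Suppose $B>\gcd(v)$ is odd and is prime to the circumferences, in units of $e$, of the cylinders of $Y$ parallel to $v$.
Then the surfaces $Y\#T$, where $\Lambda$ has index $B$ and $\Lambda+\bZ e=\bZ^2$, are related by matrices congruent to the identity modulo $2$.
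\end{lemma}

\begin{proof}
Take $e=(1,0)$.
The lattices in question are spanned by $(B,0)$ and $(t,1)$, with $t\in\bZ/B$.
Let $k$ be twice the product of the circumferences.
The horizontal shear by $k$ preserves $(Y,v)$ and replaces $t$ by $t+k$.
\end{proof}

\subsection{Moving along one band}

\begin{proposition}
\label{prop:move}
Let $y$ and $y'=y+\gamma_k^*\otimes w$ be good, with $w\in Q\bZ^2$.
Suppose that for some frame, $hy/\sqrt n$ is sufficiently close to $\cB_0$ and $hw/\sqrt n$ is sufficiently small.
Then there are good surfaces over $y$ and over $y'$, and they all lie in one orbit.
\end{proposition}

Here ``sufficiently'' does not depend on $n$.
In the proofs we write $\gamma$ for $\gamma_k$.

\begin{proof}[Proof in case \textup{(I)}]
We show that all the surfaces over $y$ or $y'$ with $\Lambda+\bZ\gamma=\bZ^2$ lie in one orbit.
This suffices.
Indeed $B$ is odd, so for each $p\mid B$ some line in $\bF_p^2$ avoids any three given nonzero vectors.
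Hence there is a $\Lambda$ of index $B$ such that $\bZ^2/\Lambda$ is generated by each of $\gamma_1$, $\gamma_k$ and $v/\gcd(v)$.
The last condition ensures that the slit embeds.

\paragraph{A normal form.}
Apply $\SL_2\bZ$ to make $\gamma$ horizontal.
Let $\Pi$ be the union of $T$ and the band, and let $A$ be its area.
The complement of $\Pi$ is the same for all the surfaces considered.
The boundary of $\Pi$ consists of two horizontal unit segments, and gluing them gives a surface in $\cH(2)$.

A horizontal leaf of $\Pi$ is a leaf of $T$ with one loop around the band inserted at each crossing of the slit.
Since $\Lambda+\bZ\gamma=\bZ^2$, it follows that $\Pi$ is a single cylinder $\bR/A\bZ\times[0,1]$.
Its bottom consists of the boundary segment $[0,1]$, followed by intervals $I,I'$ of lengths $l$ and $l'=A-1-l$.
Its top consists of the boundary segment $[t,t+1]$, followed by $I',I$.
Put $\sigma=t-l$.
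The fillings of this shape are thus indexed by
\[
(l,\sigma)\in\{1,\dots,A-2\}\times\bZ/A.
\]

\paragraph{Re-cutting.}
Lift $\sigma$ to an integer.
Let $1\leq j\leq l'$ and $\kappa=(l'+1)/j$.
Flow the segment $[0,1]$ in the direction $(\sigma-\kappa,1)$.
It passes $j-1$ times through the interior of $I'$, at the bottom positions $[-i\kappa,1-i\kappa]$, and then lands exactly on $[t,t+1]$.
So it sweeps out a parallelogram whose other side is
\[
\tilde v=(j\sigma+l-A,\ j).
\]
Similarly, for $j\leq l$ and $\kappa=(l+1)/j$, the direction $(\sigma-1+\kappa,1)$ gives a parallelogram passing through $I$, with
\[
\tilde v=(j\sigma+l+1-j,\ j).
\]
In either case the rest of $\Pi$ is a torus of area $A-j$ slit along $\tilde v$.
This presents the surface as $\tilde Y\#\tilde T$, where $\tilde Y$ depends only on $\tilde v$.

Let $J$ be the set of $1\leq j\leq A/4$ for which $A-j$ is prime.
For $j\in J$ this prime exceeds $n/2$, so it exceeds the area of $\tilde Y$ and every circumference in $\tilde Y$.
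The lattice of $\tilde T$ does not contain the direction of $\tilde v$, because the slit embeds.
So by Lemma~\ref{lem:twist}, two fillings with the same $\tilde v$ are equivalent.
Since $j\leq A/4$, at least one of the two formulas applies to both of the fillings
\begin{equation}
\label{eqn:relation}
(l,\sigma)\quad\text{and}\quad(l-j,\sigma+1)
\end{equation}
whenever $l$ and $l-j$ are both in range.
These two fillings are therefore equivalent.

\paragraph{Counting classes.}
By the Siegel--Walfisz theorem, the differences of elements of $J$ have greatest common divisor $2$ when $A$ is large.
So the vectors $(j,-1)$ generate a subgroup of index $2$ in $\bZ^2$.
The steps in any combination of them can be ordered so that $l$ stays in range, provided its first and last values are in range.
The moves \eqref{eqn:relation} thus have at most two equivalence classes.

The moves are realized by matrices congruent to the identity modulo $2$, so they preserve the sign of the vertical permutation.
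Both signs occur, because changing $t$ by one multiplies this permutation by an $A$-cycle, and changing $l$ by one multiplies it by an $(A-1)$-cycle.
So fillings of equal sign are equivalent.

Finally, the sign for $Y\#T$ is the product of the signs for $Y$ and for $T$ with $(-1)^{v_1}$.
The sign for $T$ is $+1$ because $B$ is odd.
The other two factors depend only on $y$ modulo $2$, by \eqref{eqn:sign}.
So all the surfaces considered have the same sign.
\end{proof}

\begin{proof}[Proof in case \textup{(II)}]
The circumferences of the cylinders of $Y$ parallel to $v$ divide $\gcd(v)P$.
By Lemma~\ref{lem:twist}, the good surfaces over $y$ lie in one orbit, and so do those over $y'$.
We join the two orbits through a third class $y''$.

\paragraph{Re-cutting.}
Let $a\in\Lambda$ be primitive and satisfy \eqref{eqn:admissible} after rescaling to total area one.
The parallelogram in $T$ spanned by $v$ and $a$ joins the band to form an annulus in $X$, of holonomy $\gamma+a$.
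By \eqref{eqn:admissible}, the same annulus is also tiled by parallelograms with the sides $\eta_i$ and $a$ and with base $v''=v+\gamma+a$.
So $X=Y''\#T''$, where $Y''$ is again a stack, the lattice of $T''$ contains $a$, and
\begin{gather*}
y''=y+\gamma^*\otimes(\gamma+a),\\
B''=B+\det(\gamma,a),\qquad A_i''=A_i+\det(\gamma+a,\eta_i).
\end{gather*}
Starting from $y'$ and $a'=a-w$ gives the same surface $Y''$.

We look for $a$ such that $a$ and $a'$ are primitive in $\bZ^2$ and each of the pairs
\begin{equation}
\label{eqn:pairs}
\begin{gathered}
\{B,\ \det(v,a)\},\qquad \{B',\ \det(v',a')\},\\
\{B'',\ \det(v'',a)\det(v'',a')P''\}
\end{gathered}
\end{equation}
is coprime.
The lattices $\bZ a+B\bZ^2$ and $\bZ a'+B'\bZ^2$ then give good surfaces over $y$ and $y'$, and Lemma~\ref{lem:twist} for $Y''$ shows that they are equivalent.

\paragraph{Choosing $a$.}
Fix $a$ modulo $Q$ so that $a\neq0$ and $\det(\gamma,a)=0$ modulo each $p\mid Q$.
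Then $B''\equiv B'\equiv B$ is a unit at these primes.
In this residue class, the vectors which satisfy \eqref{eqn:admissible} for both $y$ and $y'$ contain a square of side $\gg n^\delta$.
We check the hypotheses of Lemma~\ref{lem:sieve}, which are clear except for the last pair in \eqref{eqn:pairs}.

The function $B''$ of $a$ is affine and nonconstant.
It is not proportional to $\det(v'',a)=\det(v+\gamma,a)$, since it equals $B$ at $a=0$.
For the same reason it is not proportional to $\det(v'',a')$.
It is not proportional to $A_i''$, since both are positive at $a=-\gamma$ while their derivatives along $v$ have opposite signs.

Suppose a prime $p\nmid Q$ divides all the coefficients of $B''$.
Then $\gamma\equiv0$ and $B\equiv B'\equiv0$ modulo $p$.
As $y$ and $y'$ are good, $v$, $v'$ and all the $A_i$ are nonzero modulo $p$.
So no factor of the second polynomial vanishes identically modulo $p$.
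\end{proof}

\subsection{Proof of Theorem~\ref{thm:special}}

First let $y\equiv y'\equiv y_0\bmod Q^2$ be good, with a common frame $h$ in which $hy/\sqrt n$ and $hy'/\sqrt n$ are within a small fixed distance $\rho$ of one point of $\cB_0$.
By the choice of $Q$ we can write $y'-y=\sum_k\gamma_k^*\otimes Qt_k^0$ with $t_k^0\in\bZ^2$.
For $t=(t_1,\dots,t_s)\in(\bZ^2)^s$ and $1\leq j\leq s$ put
\[
y_j=y+\sum_{k\leq j}\gamma_k^*\otimes Qt_k,\qquad
y_j'=y'+\sum_{k\leq j}\gamma_k^*\otimes Q(t_k-t_k^0).
\]
Then $y_s=y'_s$.
By Proposition~\ref{prop:move}, it suffices to find $t\in[0,n^{\delta/2}]^{2s}$ for which all these classes are good.

We apply Lemma~\ref{lem:sieve} to the conditions of Definition~\ref{def:good}.
They hold at the primes dividing $Q$, for every $t$.
No prime divides all the coefficients of a family, because its values are coprime at $t=0$ or at $t=t^0$.
It remains to exclude common factors.

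The two coordinates of $y_j(\gamma_k)$ are given by the same linear form in disjoint sets of variables, plus constants which are not both zero.
So they have no common nonconstant factor, and this settles case (I).

In case (II), fix small values of $t_1,\dots,t_{j-1}$.
As a function of $t_j$, the polynomial $B(y_j)$ is affine and nonconstant.
It does not divide both coordinates of $v$, and by the sign argument above it is not proportional to any $A_i$.
So a common factor of the family does not involve $t_j$.
It then divides the coefficients of $t_j$ in $B(y_j)$, which are multiples of the coordinates of $y_{j}(\gamma_j)$ by $\pm Q$.
Hence it is constant.
The classes $y_j'$ are treated in the same way.

Next, for any frame $h$, each ball of radius $\rho/10$ centered in $\cB_0$ contains $hy/\sqrt n$ for some good $y\equiv y_0\bmod Q^2$.
This is Lemma~\ref{lem:sieve} with $y$ itself as the variable.
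Its hypotheses hold because each $\gamma_k$ is a primitive class, and because $B$ is irreducible, is nonzero at $y=0$, and is nonconstant modulo every prime.

We have thus assigned an orbit to each pair consisting of a frame and a point of $\cB_0$, and the assignment is locally constant.
The set of pairs is connected, so the theorem follows.
\qed

\section{Density of closed orbits}
\label{sec:dense}

\subsection{The statement}

Let $\cO_k$ be a generic sequence of closed orbits of primitive surfaces with $n_k$ squares, lifted to a congruence cover $\hH$.
Let $\nu_k$ be the invariant probability measure on $\cO_k$.
We usually omit the index $k$, and $o(\cdot)$ refers to $k\to\infty$.

\begin{theorem}
\label{thm:dense}
For every chart in $\hH$ there is a $\delta>0$ such that, for large $k$, the orbit $\cO_k$ meets every ball of radius $n_k^{-\delta}$ centered in the chart.
\end{theorem}

\begin{proof}
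Otherwise, along a subsequence, $\cO_k$ misses a ball of radius $n^{-\delta_k}$ with $\delta_k\to0$.
Increasing $\delta_k$, we may assume that $\delta_k\log n\to\infty$.

Fix a chart $U$ which is the product of a transversal and a neighborhood of the identity in $\SL_2\bR$.
Let $x=(\alpha,\beta)$ be a random point of $U$, with law proportional to $\nu$.
We reach a contradiction in three steps.

In Step 1 we find a scale $r$ at which the directions of $\alpha$ and $\beta$ are almost independent.
In Step 2 we show that neither direction concentrates near a small family of hyperplanes.
In Step 3 we use that the law of $\alpha$ is smooth in the direction of $\beta$.
By the first two steps it is then smooth in all directions, and the spectral gap gives density.
\end{proof}

We write $H$ for Shannon entropy and $I$ for mutual information.
For a nonzero vector $\alpha$, let $[\alpha]_r$ be the cube of a fixed grid of side $r$ which contains $\alpha/\|\alpha\|$.

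\subsection{Proof of Step 1}

\begin{proposition}
\label{prop:indep}
There is a scale $r=e^{-\ell}$, with $\delta_k\log n=o(\ell)$ and $\ell=o(\log n)$, such that
\[
I\big([\alpha]_r;[\beta]_r\big)=o(\ell).
\]
\end{proposition}

\begin{proof}
Consider the first return map of $g_1$ to $U$.
In coordinates it is $(\alpha,\beta)\mapsto(e^tM\alpha,e^{-t}M\beta)$, where $t$ is the return time and $M\in\Gamma$ satisfies $\log\|M\|\ll t$.
The successive matrices $M_i$, for $i\in\bZ$, form a stationary process.
By (D1) and Kac's lemma, the mean of $t$ is bounded independently of $k$.
There are $e^{O(R)}$ integer matrices with $\log\|M\|\leq R$, so $H(M_1)$ is bounded as well.

Put $E(m)=H(M_1,\dots,M_m)$.
The sequence $E(m)/m$ is nonincreasing and bounded.
The number of powers of two between $\delta_k^{1/2}\log n$ and $\delta_k^{1/4}\log n$ tends to infinity.
So one of them, say $m$, satisfies
\[
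I\big(M_{-m+1},\dots,M_0;\ M_1,\dots,M_m\big)=2E(m)-E(2m)=o(m).
\]

Now let $M=M_m\cdots M_1$ and let $t$ be the total time.
The decomposition $V_\bR=\bR M\alpha\oplus(M\beta)^\perp$ is uniformly transverse.
The map $M^{-1}$ stretches the first summand by a factor comparable to $e^t$.
By (D2), its norm on the second is $O(e^{t-cm})$ for a fixed $c>0$.
So the longest column of $M^{-1}$ determines the direction of $\alpha$ up to $O(e^{-cm})$.
In the same way, $M_{-m+1},\dots,M_0$ determine the direction of $\beta$.
Take $\ell=cm$.
\end{proof}

\subsection{Proof of Step 2}

\begin{proposition}
\label{prop:hyperplanes}
Fix $\theta>0$, and for each $k$ take a family of $r^{-o(1)}$ hyperplanes in $V_\bR$.
The probability that $\beta$ lies within $r^\theta$ of one of them tends to zero.
The same holds for $\alpha$.
\end{proposition}

Suppose the plane of $x$ is not within $r^{\theta/2}$ of a given hyperplane.
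Then on the $\SL_2\bR$-plaque of $x$, the vector $\beta$ is within $r^\theta$ of that hyperplane with probability $O(r^{\theta/2})$.
So it suffices to bound the probability that $\alpha$ and $\beta$ are both close to one hyperplane of the family.

\paragraph{Thin sets.}
Take limits in $k$ along an arbitrary nonprincipal ultrafilter.
A sequence $E=(E_k)$ of Borel subsets of $\hH$ is \emph{$j$-thin} if there are finitely many charts, a number $\theta>0$, and families of $r^{-o(1)}$ subspaces of $V_\bR$ of dimension $j$, with the following property.
Each $x\in E_k$ lies in one of the charts, and there both of its components are within $O(r^\theta)$ of a subspace $W(x)$ from the family.
Let $c_j$ be the supremum of $\lim\nu(E)$ over $j$-thin sequences.
Define $\bar c_j$ in the same way, using $\overline V_\bR$ and the absolute periods.
We have to show that $c_{d-1}=0$.
Clearly $c_1=\bar c_1=0$.

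Finite unions and $\SL_2\bR$-translates of $j$-thin sequences are $j$-thin.
Suppose $x$ is within $r^\theta$ of two $j$-dimensional subspaces whose distance is at least $r^{\theta/2}$.
Then it is within $O(r^{\theta/2})$ of a $(j-1)$-dimensional subspace determined by the pair.

Assume that $c_{j-1}=0<c_j$, and take $E$ with $\lim\nu(E)>c_j-\epsilon$.
The preceding remarks give, for each $h\in\SL_2\bR$:
\begin{itemize}
\item[$(*)$] Outside a set of limit measure at most $\epsilon$, each $x\in E$ has $hx\in E$, and $W(hx)$ is within $O(r^{\theta/2})$ of the parallel transport of $W(x)$.
\end{itemize}
Push $\nu|_E$ forward by $x\mapsto(x,W(x))$, let $k\to\infty$, and then let $\epsilon\to0$.
Any limit is an invariant measure of mass $c_j$ on the Grassmann bundle.
Its projection is dominated by $\mu$, so it equals $c_j\mu$ by ergodicity.
All of this applies to $\bar c_j$ as well.

\paragraph{Absolute planes.}
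We first show that $\bar c_2=0$.
This is where the size of $n$ is used.

Let $U_0$ be a chart of surfaces $Y\#T$ as in Section~\ref{sec:special}.
They contain a subsurface $\Pi$ of genus one, bounded by two homologous closed saddle connections of class $e$.
In case (I), $\Pi$ is the union of $T$ and the band and $e=\gamma$.
In case (II), $\Pi=T$ and $e=v$.
Choose $U_0$ and a basis $a,b$ of $H_1(T)$ so that $a$ is a closed geodesic which avoids the slit, and so that $\det(e,a)$ and $\det(e,b)$ are bounded away from zero.

For $x\in\cO_k\cap U_0$, these two determinants generate a discrete group $q^{-1}\bZ$, which defines $q=q(x)>0$.
Their ratio $R(x)$ is a rational number of height $O(q)$.

\begin{lemma}
\label{lem:height}
There are $c>0$, an open set $U_1$ and elements $h_1,\dots,h_K\in\SL_2\bR$ with $h_iU_1\subset U_0$, such that $\max_iq(h_ix)\gg n^c$ for all $x\in\cO_k\cap U_1$.
\end{lemma}

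\begin{proof}
If $hx\in U_0$, then near $x$ the function $R\circ h$ is a nonconstant rational function of the plane $\tau\subset\overline V_\bR$, defined over $\bQ$.
The differentials of all these functions span a nonzero invariant measurable subbundle of $\Hom(\tau,\tau^\perp)^*$.
By (D4) it is the whole bundle.

So on some open set $U_1$, finitely many of the functions $R\circ h_i$ generate a field over which the ratios of Pl\"ucker coordinates of $\tau$ are algebraic.
Shrink $U_1$ so that the leading coefficients of the corresponding equations do not vanish.
The height of $\tau$ is then bounded by a fixed power of the heights of the $R(h_ix)$.
On the other hand, the Pl\"ucker vector of a primitive integral class is primitive, and it pairs to $n$ with the intersection form.
So the height of $\tau$ is $\gg n$.
\end{proof}

\begin{lemma}
\label{lem:frostman}
For any interval $J$ and any large $q_0$,
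\[
\nu\{x\in U_0:\ q(x)\geq q_0,\ \det(e,a)\in J\}\ll|J|+1/q_0.
\]
\end{lemma}

\begin{proof}
Lift $\nu$ to the space of pairs consisting of a surface and a subsurface $\Pi$ as above, with $e$ of bounded length.
By (D1) the lifted measure has bounded mass.
It is preserved by the flow which applies the shear $w\mapsto w+t\det(e,w)e$.
The number $q$ is constant along this flow.
We bound the proportion of time which an orbit spends in the given set.

At each visit, the marking provides a closed geodesic $a\subset\Pi$ of bounded length, and $\det(e,a)$ takes one of at most $q|J|+1$ values.
Suppose that visits at times $t,t'$ give geodesics $a,a'$ with the same value.
At time $t$ the length of $a'$ is $O(1+|t-t'|)$, and so
\[
|\langle a,a'\rangle|\ll1+|t-t'|.
\]
Modulo boundary classes, $H_1(\Pi)$ has rank two, and $a-a'$ lies in the kernel of $\det(e,\cdot)$.
If $a-a'$ is nonzero there, then $\langle a,a'\rangle$ is a nonzero multiple of $q\det(e,a)$, so $|t-t'|\gg q$.
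If it is zero, then the two geodesics do not cross, since all their crossings have the same sign.
Their holonomies then differ by $0$ or $\pm e$, which forces $|t-t'|\ll1$.

So in a time interval of length comparable to $q$, each value accounts for a bounded amount of time.
\end{proof}

Suppose $\bar c_2>0$, and take $E$ as in $(*)$.
As $\epsilon\to0$, the limit of $\nu|_E$ tends to $\bar c_2\mu$.
So for small $\epsilon$, the points $x\in E\cap U_1$ with all $h_ix\in E$ have positive limit measure.
By Lemma~\ref{lem:height}, so do the points of $E\cap U_0$ with $q\gg n^c$.
But on $E\cap U_0$ the function $\det(e,a)$, which depends only on the absolute plane, takes values in $r^{-o(1)}$ intervals of length $O(r^\theta)$.
By Lemma~\ref{lem:frostman}, the measure of these points is at most $r^{-o(1)}(r^\theta+n^{-c})$.
This tends to zero, so $\bar c_2=0$.

\paragraph{Absolute subspaces.}
Suppose $\bar c_{j-1}=0<\bar c_j$ with $3\leq j<2g$.
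We obtain an invariant measure on the subspaces $W$ with $\tau\subsetneq W\subsetneq\overline V_\bR$.
Intersecting with $\tau^\perp$ contradicts Corollary~\ref{cor:nomeasure}.
So $\bar c_{2g-1}=0$.

\paragraph{Relative subspaces.}
Suppose $c_{j-1}=0<c_j$ with $j<d$, and take $E$ as in $(*)$.
Let $W^0\subset H_1(X,\Sigma;\bR)$ be the annihilator of $W(x)$, and let $\partial$ be the boundary map to $\bR^\Sigma$.
If a unit vector $\lambda\in W^0$ has $\|\partial\lambda\|\leq r^{\theta/10}$, then the absolute periods of $x$ are within $O(r^{\theta/10})$ of a hyperplane determined by $W(x)$.
Since $\bar c_{2g-1}=0$, we may discard these points.

At the remaining points $\partial$ is injective on $W^0$.
Choose $\lambda\in W^0$ at random, so that $\partial\lambda$ is uniform on the unit sphere of $\partial W^0$.
This rule commutes with parallel transport, because the zeros are labeled.
The law of the line $\bR\lambda$ moves by $o(1)$ when $W$ moves by $O(r^{\theta/2})$.
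So $(*)$ yields in the limit an invariant measure on the lines in $\ker x$.
This again contradicts Corollary~\ref{cor:nomeasure}, and Proposition~\ref{prop:hyperplanes} is proved.
\qed

\subsection{Proof of Step 3}

Multiply $\alpha/\|\alpha\|$ by an independent uniform scalar in $[1,2]$, and let $\sA$ be the cube of side $r$ which contains the result.
Put $\sB=[\beta]_r$.
By Proposition~\ref{prop:indep}, $I(\sA;\sB)=o(\ell)$.
We identify cubes with their centers.

Let $\sB_1,\dots,\sB_d$ be conditionally independent copies of $\sB$ given $\sA$, and write $\sB_\bullet$ for the tuple.
Then
\begin{equation}
\label{eqn:info}
I(\sA;\sB_\bullet)\leq d\,I(\sA;\sB),\qquad
I(\sB_i;\sB_1,\dots,\sB_{i-1})\leq I(\sA;\sB).
\end{equation}

\paragraph{The samples span.}
Fix $\theta>0$.
We claim that $|\det(\sB_1,\dots,\sB_d)|\geq r^{d\theta}$ with probability $1-o(1)$.

Choose $\kappa\to0$ so slowly that $I(\sA;\sB)+1=o(\kappa\ell)$.
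Successively remove $r^\theta$-neighborhoods of hyperplanes, as long as one of them carries remaining mass at least $r^\kappa$ for the law of $\sB$.
At most $r^{-\kappa}$ are removed, so by Proposition~\ref{prop:hyperplanes} the total mass removed is $o(1)$.

Consider the event that $\sB_i$ is not in the removed set and is within $r^\theta$ of the span of its predecessors.
If $\sB_i$ were independent of its predecessors, this would have probability at most $r^\kappa$.
Mutual information is the relative entropy with respect to the independent coupling.
So by \eqref{eqn:info} the true probability is at most $(I(\sA;\sB)+\log2)/(\kappa\ell)=o(1)$.
This proves the claim.

\paragraph{Full entropy.}
Let $\pi_i$ be the cube of side $r$ which contains the orthogonal projection of $\sA$ along $\sB_i$.
Given the plane of $x$, the pair $(\sA,\sB)$ has entropy $3\ell-O(1)$, because $\nu$ is Haar measure on each plaque.
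The pair formed by $\sB$ and the projection takes only $O(r^{-2})$ values on that plane.
Hence $H(\sA\mid\pi_i,\sB_i)\geq\ell-O(1)$.
Using \eqref{eqn:info},
\begin{equation}
\label{eqn:lines}
\begin{aligned}
H(\sA\mid\pi_i,\sB_\bullet)&=H(\sA\mid\sB_\bullet)-H(\pi_i\mid\sB_\bullet)\\
&\geq H(\sA\mid\sB_i)-H(\pi_i\mid\sB_i)-o(\ell)\ \geq\ \ell-o(\ell).
\end{aligned}
\end{equation}

Condition on a value of $\sB_\bullet$ with determinant at least $r^{d\theta}$.
Let $z_1,\dots,z_d$ be the coordinates of $\sA$ in this basis, rounded to multiples of $r^{1-d\theta}$.
The cube $\pi_i$ determines each $z_j$ with $j\neq i$ up to $O(1)$ choices.
The pair $(\pi_i,z_i)$ determines $\sA$ up to $O(r^{-d\theta})$ choices.
So for the conditioned law,
\[
H(\sA)\geq\sum_iH(z_i\mid z_1,\dots,z_{i-1})\geq\sum_i\big(H(\sA\mid\pi_i)-d\theta\ell-O(1)\big).
\]
Average over $\sB_\bullet$ and apply \eqref{eqn:lines}.
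As $\theta$ is arbitrary, $H(\sA)\geq d\ell-o(\ell)$.

Therefore $[\alpha]_r$ has entropy $(d-1)\ell-o(\ell)$, and by symmetry so does $[\beta]_r$.
By Proposition~\ref{prop:indep}, the pair takes at least $r^{-2(d-1)+o(1)}$ values.
The two directions and the geodesic flow give coordinates on $U$.
So the $r$-neighborhood of $\cO_k$ has $\mu$-measure $r^{o(1)}$.

\paragraph{The spectral gap.}
By (D3) there is a compactly supported probability measure on $\SL_2\bR$ whose averaging operator $\mathcal A$ has norm at most $1/2$ on $L^2_0(\hH)$.
Let $\Omega$ be a ball of radius $r^c$ centered in the given chart, so that $\mu(\Omega)\geq r^{2dc}$.
The function $\mathcal A^j1_\Omega$ vanishes on a set of measure at most $4^{-j}/\mu(\Omega)$.
For $j=\lceil2dc\ell\rceil$, this is less than the measure of the $r$-neighborhood of $\cO_k$.

So some point within $r$ of $\cO_k$ is carried into $\Omega$ by an element of norm $e^{O(j)}=r^{-O(c)}$.
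If $c$ is a small enough constant, (D2) shows that $\cO_k$ comes within $2r^c$ of the center of $\Omega$.
Since $\delta_k\log n=o(\ell)$, we have $2r^c<n^{-\delta_k}$ for large $k$.
This contradiction proves Theorem~\ref{thm:dense}.
\qed

\section{Classification}
\label{sec:final}

In this section we find a good surface in each orbit of a generic sequence, and then prove the results stated in the introduction.

\subsection{Sieving near a Teichm\"uller curve}

\paragraph{Setup.}
Let $U$ be a chart of surfaces $Y\#T$ with $Y\in\cB_0$, and let $a,b$ be an oriented basis of $H_1(T)$.
Consider the following families of polynomials in $x$.
In case (I) they are the two coordinates of $x(\gamma_k)$, for each $k$, and the triple
\[
\{\det(a,b),\ \det(a,\gamma_1),\ \det(b,\gamma_1)\}.
\]
In case (II) there is the single family
\[
\{\det(a,b),\ \det(v,a)P,\ \det(v,b)P\}.
\]
They involve only absolute periods, and none of them has a common factor.
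If each family takes coprime values at an integral class, then the coprimality conditions of Definition~\ref{def:good} hold.
At the class $\xi$ of Lemma~\ref{lem:class}, no family vanishes modulo any prime.

By (D1) and (D4), we can fix a point $x_*\in U$ on the orbit of a square-tiled surface whose affine group is Zariski dense in $G=\SL(\tau_*)\times\Symp(\tau_*^\perp)$.
The one-parameter groups through its affine multitwists generate a connected normal subgroup of $G$.
The multitwist in the direction of $v$ has at least two independent core curves, so it is nontrivial on both factors.
The subgroup is therefore all of $G$.

So there are affine multitwists, acting on $V$ by unipotent matrices $M_1,\dots,M_m$, such that the polynomial map
\[
M(t)=M_1^{t_1}\cdots M_m^{t_m}
\]
has Zariski dense image in $G$.
Substituting $M(t)x$ into the families gives families of polynomials in $t$.

\begin{lemma}
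\label{lem:families}
\leavevmode
\begin{itemize}
\item[(i)] For $x$ outside a fixed algebraic hypersurface, none of these families has a common nonconstant factor.
\item[(ii)] There is an integer $C_*\geq1$ such that, for primitive integral $x$, any prime which divides all the coefficients of a family divides $C_*$.
\end{itemize}
\end{lemma}

\begin{proof}
The map $(t,x)\mapsto(t,M(t)x)$ is a polynomial automorphism.
So the families have no common factor as polynomials in $(t,x)$, and (i) follows by specialization.

For (ii), we show that no family vanishes identically in $t$ when $x$ is a complex class whose absolute part has rank two.
The Nullstellensatz then puts a fixed multiple of a power of each $2\times2$ minor of the absolute periods into the ideal of the coefficients.
For primitive $x$ these minors are coprime, which gives (ii).

Identify homology with $\overline V_\bR=\tau_*\oplus\tau_*^\perp$, and write $a=a_1+a_2$ and $b=b_1+b_2$.
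The number $\langle a_1,b_1\rangle$ is the area of $T$ at $x_*$, so it lies strictly between $0$ and $1$.
Hence $\langle a_2,b_2\rangle\neq0$ too.
As a representation of $G$, the space $\Lambda^2\overline V_\bC$ is the sum of two invariant lines and two distinct irreducible representations, namely $\tau_*\otimes\tau_*^\perp$ and the primitive part of $\Lambda^2\tau_*^\perp$.
Since $g\geq3$, the vector $a\wedge b$ has a nonzero component in each of these two.

Suppose $\det(a,b)$ vanishes on the $G$-orbit of $x$.
Then $\Re x\wedge\Im x$ is $G$-invariant.
Being decomposable, it spans $\Lambda^2\tau_*$.
But $\det(a,b)$ is nonzero at $x_*$, a contradiction.

Finally, each $\gamma_k$ has a nonzero component in $\tau_*$, because its holonomy is nonzero.
It also has one in $\tau_*^\perp$, because it is orthogonal to $a$ and $b$.
So its $G$-orbit spans the absolute homology, and $x$ cannot vanish on it.
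\end{proof}

\begin{proposition}
\label{prop:enter}
Let $\cO_k$ be a generic sequence of orbits of primitive surfaces of a fixed type, with $n_k\to\hat n$ in $\widehat\bZ$.
Let $\xi$ be the corresponding class from Lemma~\ref{lem:class}.
Then there is a $\delta>0$ such that, for large $k$, the orbit $\cO_k$ contains a good surface as in Theorem~\ref{thm:special}.
\end{proposition}

\begin{proof}
Let $N$ be divisible by $Q^2C_*$ and by the primes which Lemma~\ref{lem:sieve} requires for our families.
By Proposition~\ref{prop:monodromy}, for large $k$ the orbit lifts to the congruence cover of level $N$ which contains $U\times\{\xi\}$.
Apply Theorem~\ref{thm:dense} to this chart, and call the exponent $\delta_1$.
Put $\delta_2=\delta_1/(4d)$.

For each $u\in V$ with $0<\|u\|\leq n^{\delta_2}$, the classes whose plane contains $u$ lie in a hypersurface of bounded degree.
Add the hypersurface of Lemma~\ref{lem:families}(i).
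This gives $O(n^{\delta_1/4})$ hypersurfaces.
In the ball of radius $n^{-\delta_1/2}$ about $x_*$, the $n^{-\delta_1}$-neighborhood of each has relative volume $O(n^{-\delta_1/2})$.
So this ball contains a ball of radius $n^{-\delta_1}$ which avoids them all, and the smaller ball contains a point of $\cO_k$.

Let $x\equiv\xi\bmod N$ be the primitive integral class of this point.
Acting by the level $N$ subgroup of $\SL_2\bZ$, we may assume $\|x\|\ll n$.
Apply Lemma~\ref{lem:sieve} to the families evaluated at $M(Nt)x$, with $t\in[0,n^{\epsilon}]^m$ and $\epsilon$ small.
At the primes dividing $N$ we have $M(Nt)x\equiv\xi$.
So we obtain a class $x'=M(Nt)x$ at which every family takes coprime values.

The matrix $M(Nt)$ comes from an affine automorphism of $x_*$, and both it and the derivative have norm $n^{O(\epsilon)}$.
Acting by the derivative and changing the marking fixes $x_*$, and by (D2) it multiplies distances by at most $n^{O(\epsilon)}$.
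So for small $\epsilon$, the class $x'$ lies in $\GL_2^+\bR\cdot U$ and describes a surface of $\cO_k$.

Every nonzero integer vector in the plane of $x'$ has length at least $n^{\delta_2/2}$.
Act once more by the level $N$ subgroup of $\SL_2\bZ$ to make the components of $x'$ a reduced basis, up to a bounded matrix.
Then $hx'/\sqrt n\in U$ for some $h\in\SL_2\bR$ with $\|h\|\ll n^{1/2-\delta_2/2}$.
So $x'$ is a good surface for $\delta=\delta_2/3$.
\end{proof}

\subsection{Proof of the main results}
\label{subsec:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The type is an invariant of the orbit.
Suppose that it fails to be a complete invariant for every choice of $\cZ$ and $n_0$.
Enumerate the proper affine invariant manifolds.
For each $k$ there are then distinct orbits $\cO_k$ and $\cO_k'$, outside the first $k$ manifolds, with the same type and the same number $n_k\geq k$ of squares.
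Both sequences are generic.

Pass to a subsequence on which the type is constant and $n_k$ converges in $\widehat\bZ$.
By Proposition~\ref{prop:enter}, for large $k$ both orbits contain good surfaces, for the same $\xi$ and a common $\delta$.
Theorem~\ref{thm:special} gives $\cO_k=\cO_k'$, a contradiction.

Every type occurs, by Lemma~\ref{lem:exist} applied to a chart disjoint from $\cZ$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:minimal}]
By \cite[Thm.~1.5]{EFW}, all but finitely many affine invariant manifolds in $\cH$ either consist of torus covers or lie in one of finitely many manifolds of rank two.
The latter are proper since $g\geq3$.
Add them and the proper exceptions to $\cZ$, along with the finitely many curves of degree less than $n_0$.
A locus of torus covers in $\cH(2g-2)$ has a single branch point, so it is the orbit of a primitive square-tiled surface.
\end{proof}

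\begin{proof}[Proof of Corollary~\ref{cor:galois}]
Add to $\cZ$ the finitely many loci of covers of surfaces of genus between $2$ and $g-1$.
A primitive surface outside $\cZ$ then has no intermediate cover, so its monodromy group is a primitive permutation group.
The commutator of its two generators is nontrivial and moves at most $4g-4$ squares.
By Jordan's theorem on the minimal degree of primitive groups, the group contains $A_n$ when $n$ is large.

By \cite{Filip}, affine invariant manifolds are defined over $\overline\bQ$, and the Galois group permutes those in a given component of a stratum.
Replace $\cZ$ by the union of its finitely many conjugates.
Galois conjugation of a cover preserves its degree, its monodromy group, and the distribution of the Weierstrass points over the $2$-torsion points.
So it preserves $n$ and the type, and by Theorem~\ref{thm:main} it fixes each of the curves.
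\end{proof}

\end{document}
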